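\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Lv}{\mathcal L}
\DeclareMathOperator{\jac}{Jac}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\title[Proper self-mappings and a Hopf lemma in the mean]{Proper holomorphic self-mappings of smoothly bounded domains and a Hopf lemma in the mean}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a proper holomorphic self-mapping of an arbitrary smoothly bounded domain in $\C^N$, $N\ge2$, is an automorphism unless its iterates tend to the boundary. In particular, the self-map conjecture holds for every mapping with a periodic point. We assume neither pseudoconvexity, nor finite type, nor any boundary regularity of the mapping. The result follows from an extension of H.~Cartan's theorem on limits of biholomorphisms to proper mappings of unbounded degree. The main tool is an averaged transversality estimate, valid with the sharp exponent in every smoothly bounded pseudoconvex domain.
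\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the relation between CR transversality and the Jacobian of a holomorphic mapping, and its consequences for proper mappings. Let $M=\{\rho=0\}$ and $M'=\{\rho'=0\}$ be smooth real hypersurfaces in $\C^N$. A holomorphic mapping $H$ that sends $M$ into $M'$ satisfies
\begin{equation}\label{mult}
\rho'\circ H=a\rho
\end{equation}
for a smooth function $a$, and it is \emph{CR transversal} at $p\in M$ when $a(p)\ne0$. Ebenfelt and Son \cite{ES} proved that $\jac H\not\equiv0$ implies CR transversality at points of finite type. For holomorphically nondegenerate $M$ they also proved the converse. (See \cite{HZZ} for recent progress in unequal dimensions.) These are statements about a single mapping. We shall need a converse that is \emph{uniform} over all proper mappings between two given domains.

Our motivation is the self-map conjecture. It asserts that every proper holomorphic self-mapping of a smoothly bounded domain in $\C^N$, $N\ge2$, is an automorphism. Alexander \cite{A} proved this for the ball, Pinchuk \cite{P} for strictly pseudoconvex domains, and Bedford and Bell \cite{BB} for pseudoconvex domains with real-analytic boundary. Various classes of domains with rotational symmetry have also been treated; see e.g.\ \cite{Ber,CPS} and the survey \cite{Bed}. The closest work to ours is that of Opshtein \cite{O}, who approached the problem through iteration. He studied mappings smooth up to the boundary of pseudoconvex domains in $\C^2$, and settled the case of complete circular domains. Our main result makes no assumption on the boundary other than smoothness.

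\begin{theorem}\label{main}
Let $\Omega\subset\C^N$, $N\ge2$, be a smoothly bounded domain and $H\colon\Omega\to\Omega$ a proper holomorphic mapping. If $H$ is not an automorphism, then its iterates $H^k$ tend to $\partial\Omega$, uniformly on compact subsets of $\Omega$. In particular, if $H$ has a periodic point, or merely one orbit with a limit point in $\Omega$, then $H$ is an automorphism.
\end{theorem}

Theorem \ref{main} does not settle the whole conjecture. Mappings whose iterates tend to the boundary are not excluded by our methods, except in cases such as Corollary \ref{topology} below. The hypotheses of the theorem cannot be dropped.

\begin{example}
The mapping $(z_1^2,\dots,z_N^2)$ of the polydisc is proper, fixes $0$ and is not injective. For $N=1$ the boundary is smooth. For $N=2$, Berteloot and Loeb \cite{BL} obtained from Latt\`es maps a non-injective proper self-mapping, fixing $0$, of a circular domain whose boundary is smooth and strictly pseudoconvex outside finitely many circles.
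\end{example}

A classical theorem of H.~Cartan says that a limit of biholomorphisms between bounded domains cannot degenerate unless it maps into the boundary. Bell \cite{B88} and Klingenberg and Pinchuk \cite{KP} extended it to proper mappings whose degrees stay bounded. The iterates of a non-injective mapping have unbounded degrees, so these results do not apply to them. We show that, for smooth boundaries and $N\ge2$, nondegeneracy requires no bound on the degree.

\begin{theorem}\label{cartan}
Let $\Omega,\Omega'\subset\C^N$, $N\ge2$, be smoothly bounded domains. If proper holomorphic mappings $H_j\colon\Omega\to\Omega'$ converge locally uniformly to a mapping $G\colon\Omega\to\Omega'$, then $\jac G\not\equiv0$.
\end{theorem}

For pseudoconvex domains we obtain a quantitative statement, which may be viewed as a Schwarz lemma from below.

\begin{theorem}\label{schwarz}
Let $\Omega,\Omega'\subset\C^N$, $N\ge2$, be smoothly bounded pseudoconvex domains. There are a point $z_0\in\Omega$, a compact set $K\subset\Omega$ and a constant $c>0$ such that every proper holomorphic mapping $H\colon\Omega\to\Omega'$ satisfies
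\[
|\jac H(z_0)|^2\ \ge\ c\,\min_{z\in K}\,\dist\big(H(z),\partial\Omega'\big)^{N+1}.
\]
\end{theorem}

The automorphisms of the ball show that the exponent $N+1$ is sharp.

The proof requires a lower bound for the function $a$ in \eqref{mult} that does not depend on $H$. The classical Hopf lemma gives such a bound when $\rho'$ is plurisubharmonic. In general one only has plurisubharmonic functions of the form $-(-\rho')^\eta$ with $\eta<1$ \cite{DF1}, and on worm domains $\eta$ may have to be very small \cite{DF2}. Such functions give no uniform bound on a normal derivative. We show instead that the \emph{geometric mean} of the normal derivative over the boundary of an analytic disc always obeys the sharp bound (Proposition \ref{meanhopf}). This suffices, because $\log|\jac H|$ is harmonic on a suitable disc.

Domains that are not pseudoconvex are handled by a separate argument. We show that their boundaries always contain a holomorphically nondegenerate point at which the Levi form has a negative eigenvalue (Proposition \ref{nondeg}).

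We record two consequences. The second one proves the full conjecture for a class of domains that need not be pseudoconvex or of finite type.

\begin{corollary}\label{attract}
No proper holomorphic self-mapping of a smoothly bounded domain in $\C^N$, $N\ge2$, has an attracting periodic point.
\end{corollary}

\begin{corollary}\label{topology}
Let $\Omega\subset\C^N$, $N\ge2$, be a smoothly bounded domain whose boundary contains no nonconstant analytic disc. If $H_j(\Omega;\mathbb Q)\ne0$ for some $j\ge1$, then every proper holomorphic self-mapping of $\Omega$ is an automorphism.
\end{corollary}

Section \ref{prelim} collects the facts we use. The results above are proved in Section \ref{proofs}.

\section{Preliminaries}\label{prelim}

A \emph{smoothly bounded domain} is a bounded connected open set $\Omega=\{\rho<0\}$, where $\rho\in C^\infty(\C^N)$ and $d\rho\ne0$ on $\{\rho=0\}=\partial\Omega$. We write $\rho_j=\partial\rho/\partial z_j$, etc., and
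\[
\Lv_\rho(X,Y)=\sum_{j,k}\rho_{j\bar k}X_j\overline{Y_k},\qquad
\lambda_\rho=-\det\begin{pmatrix}0&\rho_{\bar k}\\ \rho_j&\rho_{j\bar k}\end{pmatrix}.
\]
The Levi form at a boundary point is the restriction of $\Lv_\rho$ to $\ker\partial\rho$. The set of strictly pseudoconvex boundary points is denoted by $S(\Omega)$; there $\lambda_\rho>0$. We call $\partial\Omega$ \emph{holomorphically nondegenerate} at $p$ if there is no nonzero germ at $p$ of a holomorphic vector field $Z$ with $Z\rho=0$ on $\partial\Omega$. The unit disc is denoted by $\mathbb D$, and $\langle\,\cdot\,\rangle$ is the mean over $\theta\in[0,2\pi]$.

A proper holomorphic mapping between domains in $\C^N$ is a surjective finite branched covering. If its source is pseudoconvex, then so is its target, since the fiberwise maximum of a continuous plurisubharmonic exhaustion is again one. The only boundary regularity theorem we use is the following result of Bell \cite{B84}, in the special case of strictly pseudoconvex points.

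\begin{theorem}[Bell]\label{bell}
A proper holomorphic mapping $H\colon\Omega\to\Omega'$ between smoothly bounded pseudoconvex domains in $\C^N$ extends $C^\infty$-smoothly to $\Omega\cup S(\Omega)$.
\end{theorem}

The three lemmas below are standard in substance, and we include their short proofs. The form $\alpha$ in the first is a version of the D'Angelo form (cf.\ \cite{BS}), and the inequality is the one underlying \cite{DF1}.

\begin{lemma}\label{alpha}
Let $\Omega'=\{\rho'<0\}$ be a smoothly bounded pseudoconvex domain. There are a smooth $(1,0)$-form $\alpha$ on $\C^N$ and a constant $C$ such that, at every point of $\overline{\Omega'}$ and for every $X\in\C^N$,
\begin{equation}\label{oka}
\Lv_{\rho'}(X,X)\ge2\re\big(\alpha(X)\,\overline{\partial\rho'(X)}\big)-C|\rho'|\,|X|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Choose a smooth $(1,0)$ vector field $n$ with $\partial\rho'(n)=1$ near $\partial\Omega'$, and put
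\[
\alpha(X)=\Lv_{\rho'}(X,n)-\tfrac12\Lv_{\rho'}(n,n)\,\partial\rho'(X),\qquad X^t=X-\partial\rho'(X)\,n .
\]
Then
\[
\Lv_{\rho'}(X,X)-2\re\big(\alpha(X)\overline{\partial\rho'(X)}\big)=\Lv_{\rho'}(X^t,X^t).
\]
The right side is a Hermitian form in $X$ with smooth coefficients. It is nonnegative on $\partial\Omega'$, where $X^t$ is complex tangential. This gives \eqref{oka}.
\end{proof}

Let $\phi$ be a holomorphic mapping from a domain in $\C^m$ into $\Omega'$, and put $v=-\rho'\circ\phi>0$. Applying \eqref{oka} to the vectors $\phi_j=\partial\phi/\partial z_j$ gives
\begin{equation}\label{super}
\sum_jv_{j\bar j}\le2\re\sum_j\alpha(\phi_j)\,\overline{v_j}+Cv\sum_j|\phi_j|^2 .
\end{equation}
Suppose that $\phi$ is smooth up to a smooth piece of the boundary and maps that piece into $\partial\Omega'$. Then the coefficients in \eqref{super} are locally bounded up to that piece. By the Hopf lemma \cite[Lemma 3.4]{GT}, the outer normal derivative of $\rho'\circ\phi$ is positive there (cf.\ \cite{F}).

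The next identity is also the basis of the argument in \cite{BB}.

\begin{lemma}\label{levidet}
Let $H$ be as in Theorem \ref{bell}. Then \eqref{mult} holds on $\Omega\cup S(\Omega)$ with a smooth function $a>0$, and
\begin{equation}\label{det}
a^{N+1}\lambda_\rho=|\jac H|^2\,(\lambda_{\rho'}\circ H)\qquad\text{on }S(\Omega).
\end{equation}
In particular, $\jac H$ has no zeros on $S(\Omega)$.
\end{lemma}

\begin{proof}
Properness gives $H(S(\Omega))\subset\partial\Omega'$, so $a=\rho'\circ H/\rho$ is smooth. It is positive by the preceding remark. Row and column operations give $\lambda_{a\rho}=a^{N+1}\lambda_\rho$ on $\{\rho=0\}$. The chain rule gives $\lambda_{\rho'\circ H}=|\jac H|^2\,\lambda_{\rho'}\circ H$.
\end{proof}

Finally, we need a form of the Hartogs extension theorem.

\begin{lemma}\label{hartogs}
Let $\Omega$ be smoothly bounded and $q\in\partial\Omega$. Suppose that $h$ maps a neighborhood of $0\in\C$ holomorphically into $\overline\Omega$, that $h(0)=q$, and that $0$ is a limit point of $h^{-1}(\Omega)$. Then there is a ball $B$ centered at $q$ such that every bounded holomorphic function $u$ on $\Omega$ extends holomorphically from $\Omega\cap B$ to $B$, with $\sup_B|u|\le\sup_\Omega|u|$.

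Such an $h$ exists whenever the Levi form at $q$ has a negative eigenvalue.
\end{lemma}

\begin{proof}
Let $n$ be the inner unit normal at $q$. There are a ball $U$ about $q$ and $t_0>0$ such that
\[
z+\tau n\in\Omega\qquad\text{if }z\in\overline\Omega\cap U,\quad |\im\tau|\le\re\tau,\quad 0<|\tau|\le2t_0 .
\]
After rescaling the variable, $h(\overline{\mathbb D})\subset U$ and $h(\overline I)\subset\Omega$ for some open arc $I\subset\partial\mathbb D$. By Runge's theorem there is a polynomial $\sigma$ with $\sigma(0)=1$ and $|\sigma|\le1/2$ on $\partial\mathbb D\setminus I$. For small $\epsilon>0$, the disc $A=h+\epsilon(1-\sigma)n$ satisfies
\[
A(0)=q,\qquad A(\partial\mathbb D)+tn\subset\Omega\ \ (0\le t\le t_0),\qquad A(\overline{\mathbb D})+t_0n\subset\Omega .
\]
Hence $w\mapsto\langle u(A(e^{i\theta})+w)\rangle$ is holomorphic in a neighborhood of the segment $[0,t_0]n$, and this neighborhood does not depend on $u$. The function equals $u(q+w)$ for $w$ near $t_0n$. By analytic continuation along the segment it gives the required extension, with the stated bound.

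If $\partial\rho(X)=0$ and $\Lv_\rho(X,X)<0$ at $q$, take $h(\zeta)=q+\zeta X+\kappa\zeta^2n$. For a suitable $\kappa\in\C$ we have $\rho\circ h=\Lv_\rho(X,X)|\zeta|^2+O(|\zeta|^3)$.
\end{proof}

\section{Proof of the main theorem and corollaries}\label{proofs}

We start with the Hopf lemma in the mean. Its point is that the constant does not depend on the disc.

\begin{proposition}\label{meanhopf}
Let $\Omega'=\{\rho'<0\}$ be a smoothly bounded pseudoconvex domain. There is a constant $C_0$ with the following property. Let $\phi\colon\mathbb D\to\Omega'$ be holomorphic and smooth up to the boundary, with $\phi(\partial\mathbb D)\subset\partial\Omega'$. Let $b$ be the outer normal derivative of $\rho'\circ\phi$ on $\partial\mathbb D$. Then, for every $s>0$,
\begin{equation}\label{mh}
\langle\log b(e^{i\theta})\rangle\ \ge\ \Big\langle\log\frac{|\rho'(\phi(e^{-s+i\theta}))|}{s}\Big\rangle-C_0 .
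\end{equation}
\end{proposition}

\begin{proof}
The constants below depend only on $\rho'$. For $\tau=s+i\theta$ with $s\ge0$, put
\[
\Phi(\tau)=\phi(e^{-\tau}),\qquad v=-\rho'\circ\Phi,\qquad \ell=\log v,\qquad A=\alpha_\Phi(\Phi').
\]
By \eqref{super}, $v_{\tau\bar\tau}\le2\re(A\overline{v_\tau})+Cv|\Phi'|^2$. Since $|A|$ is bounded by a constant times $|\Phi'|$, it follows that
\[
\ell_{\tau\bar\tau}=\frac{v_{\tau\bar\tau}}{v}-|\ell_\tau|^2\le-|\ell_\tau-A|^2+C_1|\Phi'|^2 .
\]
Moreover,
\[
4|\ell_\tau-A|^2\ge(\ell_s-2\re A)^2\ge\frac2s(\ell_s-2\re A)-\frac1{s^2}.
\]
Combining these inequalities gives
\begin{equation}\label{linear}
\ell_{ss}+\ell_{\theta\theta}+\frac2s\,\ell_s\le\frac1{s^2}+\frac4s\re A+4C_1|\Phi'|^2 .
\end{equation}

We next estimate the means of the last two terms. Put
\[
e(s)=\langle|\Phi'|^2\rangle,\qquad E(s)=\int_s^\infty e(\sigma)\,d\sigma .
\]
If $\phi=\sum c_j\zeta^j$ and $R=\max_{\overline{\Omega'}}|z|$, then $e(s)=\sum j^2|c_j|^2e^{-2js}$. Therefore
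\begin{equation}\label{energy}
\int_0^\infty E(s)\,ds=\int_0^\infty s\,e(s)\,ds=\frac14\sum_{j\ge1}|c_j|^2\le\frac{R^2}4 .
\end{equation}
The size of $A$ is not controlled by \eqref{energy}, but its mean is. Indeed, $\Phi'$ is holomorphic, so
\[
A_{\bar\tau}=\sum_{j,k}\frac{\partial\alpha_j}{\partial\bar z_k}(\Phi)\,\Phi_j'\,\overline{\Phi_k'},
\]
which is bounded by a constant times $|\Phi'|^2$. Since $\partial_s=2\partial_{\bar\tau}-i\partial_\theta$, we have $\frac{d}{ds}\langle A\rangle=2\langle A_{\bar\tau}\rangle$. Also $\langle A\rangle\to0$ as $s\to\infty$. Hence
\begin{equation}\label{meanA}
|\langle A\rangle(s)|\le C_2E(s).
\end{equation}

Now set $m(s)=\langle\ell\rangle-\log s$. By the remark after \eqref{super}, $b>0$. So $v/s$ is smooth and positive up to $s=0$. Thus $m$ is smooth on $[0,\infty)$ and $m(0)=\langle\log b\rangle$. Take the mean of \eqref{linear}, multiply by $s^2$, and use \eqref{meanA}. The result is
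\[
(s^2m')'\le s\,\kappa(s),\qquad\text{where }\kappa(s)=4C_2E(s)+4C_1s\,e(s).
\]
Consequently $m'(s)\le s^{-2}\int_0^s\sigma\kappa(\sigma)\,d\sigma$. By Fubini's theorem and \eqref{energy},
\[
m(s)-m(0)\le\int_0^\infty\kappa(\sigma)\,d\sigma\le(C_1+C_2)R^2 .
\]
This is \eqref{mh}.
\end{proof}

We next find one disc that avoids the branch loci of all proper mappings. This is the step that fails for $N=1$.

\begin{lemma}\label{disc}
Let $\Omega\subset\C^N$, $N\ge2$, be a smoothly bounded pseudoconvex domain. There is a holomorphic disc $\psi\colon\mathbb D\to\Omega$, smooth up to the boundary and with $\psi(\partial\mathbb D)\subset S(\Omega)$, which has the following property. For every mapping $H$ as in Theorem \ref{bell}, $\jac H$ has no zeros on $\psi(\overline{\mathbb D})$.
\end{lemma}

\begin{proof}
Let $p$ maximize $|z|$ on $\overline\Omega$. After a unitary change of coordinates, $p=(0,\dots,0,R)$ with $R>0$. The boundary is strongly convex near $p$. So for small $\epsilon>0$ the cap
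\[
\Omega_\epsilon=\{z\in\Omega:\re z_N>R-\epsilon\}
\]
is convex, and $\partial\Omega\cap\{\re z_N\ge R-\epsilon\}\subset S(\Omega)$. The complex line through $(0,\dots,0,R-\epsilon/2)$ parallel to the $z_1$-axis meets $\Omega$ in a smoothly bounded convex planar domain. This planar domain lies in $\Omega_\epsilon$, and its boundary lies in $S(\Omega)$. Let $\psi$ be a Riemann mapping onto it.

Let $V=\{z\in\Omega:\jac H(z)=0\}$. By Lemma \ref{levidet}, $\overline V$ does not meet $S(\Omega)$. Hence $V_1=\overline V\cap\{\re z_N\ge R-\epsilon\}$ is a compact subset of $\Omega$. Suppose that $V$ meets $\Omega_\epsilon$. Then $\re z_N$ attains its maximum over $V$ at a point of $\Omega_\epsilon$. By the maximum principle, $z_N$ is constant on an irreducible component of $V$ through that point. This component lies in $V_1$, so it is a compact analytic set of dimension $N-1\ge1$. That is impossible. Thus $\jac H$ has no zeros in $\Omega_\epsilon\cup S(\Omega)$.
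\end{proof}

\begin{proof}[Proof of Theorem \ref{schwarz}]
Take $\psi$ from Lemma \ref{disc}, and put
\[
z_0=\psi(0),\qquad K=\psi(\{|\zeta|=e^{-1}\}).
\]
In this proof $C$ denotes constants independent of $H$. The function $\lambda_\rho$ has a positive minimum on $\psi(\partial\mathbb D)$, and $\lambda_{\rho'}$ is bounded on $\partial\Omega'$. Since $\log|\jac H\circ\psi|$ is harmonic in $\mathbb D$ and continuous on $\overline{\mathbb D}$, identity \eqref{det} gives
\[
\log|\jac H(z_0)|^2=\big\langle\log|\jac H(\psi(e^{i\theta}))|^2\big\rangle
\ge(N+1)\big\langle\log a(\psi(e^{i\theta}))\big\rangle-C .
\]
Apply Proposition \ref{meanhopf} to $\phi=H\circ\psi$, with $s=1$. By \eqref{mult}, $b$ is the product of $a\circ\psi$ and the outer normal derivative of $\rho\circ\psi$. The second factor is bounded and independent of $H$. Therefore
\[
\big\langle\log a(\psi(e^{i\theta}))\big\rangle\ge\min_K\log|\rho'\circ H|-C .
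\]
Since $|\rho'|$ is comparable to the boundary distance on $\Omega'$, the theorem follows.
\end{proof}

We turn to domains that are not pseudoconvex.

\begin{proposition}\label{nondeg}
If a smoothly bounded domain $\Omega$ is not pseudoconvex, then there is a point $p\in\partial\Omega$ at which the Levi form has a negative eigenvalue and $\partial\Omega$ is holomorphically nondegenerate.
\end{proposition}

\begin{proof}
Let $P\ne\emptyset$ be the open subset of $\partial\Omega$ on which the Levi form has a negative eigenvalue. Let $r$ be the largest rank of the Levi form on $P$, and let $P_r\subset P$ be the open set where this rank is attained. At points of $\partial\Omega$, consider the form
\[
\Theta=\partial\rho\wedge\bar\partial\rho\wedge(\partial\bar\partial\rho)^r
\]
on $\C^N$. It is nonzero exactly where the Levi form has rank at least $r$. At a point of rank $r$, diagonalizing the Levi form shows that $\Theta$ is a constant multiple of $\Xi\wedge\overline\Xi$ for an $(r+1,0)$-form $\Xi$.

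We claim that $\Theta=0$ on $\overline{P_r}\setminus P_r$. Indeed, a point of $\overline{P_r}$ at which $\Theta\ne0$ has rank exactly $r$. Its nonzero eigenvalues are then the limits of the nonzero eigenvalues at nearby points of $P_r$. So one of them is negative, and the point lies in $P_r$.

Choose $C$ such that, for every $j$, the complex Hessian of $\log|\rho_j|$ is at least $-C$ times the identity on the compact set
\[
M_j=\big\{z\in\partial\Omega:|\rho_j|\ge|\partial\rho|/(2\sqrt N)\big\}.
\]
Put $t=(r+2)C+2$. By the claim, $|\Theta|e^{t|z|^2}$ attains its maximum over $\overline{P_r}$ at a point $p\in P_r$. Then
\[
u=\log|\Theta|+t|z|^2-|z-p|^2
\]
has a strict maximum over $P_r$ at $p$. Fix $j$ such that $M_j$ contains a neighborhood of $p$ in $\partial\Omega$.

Suppose that $Z$ is a holomorphic vector field near $p$ with $Z\rho=0$ on $\partial\Omega$. Its complex flow $\varphi_\zeta$ preserves $\partial\Omega$, so $\rho\circ\varphi_\zeta=a_\zeta\rho$ with $a_\zeta>0$ for small $\zeta$. Fix $y\in\partial\Omega$ near $p$. Put $\gamma(\zeta)=\varphi_\zeta(y)$ and $T(\zeta)=(d\varphi_\zeta(y))^{-1}$, and note that $T$ is holomorphic in $\zeta$. Then
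\[
(\partial\rho)_{\gamma(\zeta)}=a_\zeta(y)\,T(\zeta)^*(\partial\rho)_y,\qquad
\Theta_{\gamma(\zeta)}=a_\zeta(y)^{r+2}\,T(\zeta)^*\Theta_y .
\]
By the first identity, $\log a_\zeta(y)-\log|\rho_j(\gamma(\zeta))|$ is harmonic in $\zeta$. By the second,
\[
\log|\Theta_{\gamma(\zeta)}|=(r+2)\log a_\zeta(y)+\log|T(\zeta)^*\Xi|^2+\text{const},
\]
and $\log|T(\zeta)^*\Xi|^2$ is subharmonic. Our choice of $t$ now gives
\begin{equation}\label{subh}
(u\circ\gamma)_{\zeta\bar\zeta}\ge|\gamma'|^2 .
\end{equation}

Assume that some coefficient $Z_k$ of $Z$ is not identically zero. Then $Z_k$ vanishes on no open subset of $\partial\Omega$. Since the maximum of $u$ at $p$ is strict, for small $\epsilon>0$ the function $u+\epsilon\log|Z_k|$ has a local maximum on $\partial\Omega$ at a point $y$ near $p$ with $Z_k(y)\ne0$. Along the orbit $\gamma$ through $y$, the function $\log|Z_k|$ is harmonic and $\gamma'(0)\ne0$. This contradicts \eqref{subh}. Hence $Z\equiv0$.
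\end{proof}

\begin{proof}[Proof of Theorem \ref{cartan}]
Suppose first that $\Omega$ is pseudoconvex. Then so is $\Omega'$. Apply Theorem \ref{schwarz} to $H_j$ and let $j\to\infty$. Since $G(K)$ is a compact subset of $\Omega'$, we obtain $\jac G(z_0)\ne0$.

Suppose now that $\Omega$ is not pseudoconvex, and take $p$ from Proposition \ref{nondeg}. By Lemma \ref{hartogs}, the $H_j$ extend to a uniformly bounded family of holomorphic mappings on a ball $B$ about $p$. By properness they map $\partial\Omega\cap B$ into $\partial\Omega'$. By Montel's theorem, $G$ also extends to $B$, and $G(\partial\Omega\cap B)\subset\partial\Omega'$.

Assume that $\jac G\equiv0$. As in the proof of the converse statement in \cite{ES}, linear algebra over the meromorphic germs at $p$ gives a nonzero germ of a holomorphic vector field $Z$ with $ZG=0$. By the choice of $p$, there is a point $y\in\partial\Omega$ near $p$ with $Z\rho(y)\ne0$. The complex orbit of $Z$ through $y$ is transversal to $\partial\Omega$, so it enters $\Omega$. Since $G$ is constant on this orbit, we get $G(y)\in G(\Omega)\subset\Omega'$. This contradicts $G(y)\in\partial\Omega'$.
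\end{proof}

Without pseudoconvexity, a limit of holomorphic mappings into $\Omega$ may touch the boundary without lying in it. The next lemma shows that this does not happen for iterates of a proper mapping.

\begin{lemma}\label{dichotomy}
Let $H$ be a proper holomorphic self-mapping of a smoothly bounded domain $\Omega$. Suppose that $H^{k_j}\to G$ locally uniformly, where $k_1<k_2<\cdots$. Then either $G(\Omega)\subset\Omega$ or $G(\Omega)\subset\partial\Omega$.
\end{lemma}

\begin{proof}
Otherwise $D=G^{-1}(\Omega)$ is a nonempty open proper subset of $\Omega$. Choose a ball in $D$ whose boundary contains a point $z_1\in\Omega\setminus D$, and put $q=G(z_1)\in\partial\Omega$. Restricting $G$ to the complex line through $z_1$ and the center of the ball gives a disc as in Lemma \ref{hartogs}. So all the iterates of $H$ extend to a uniformly bounded family on a ball $B$ about $q$. They map $\partial\Omega\cap B$ into $\partial\Omega$.

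The points $y_j=H^{k_j}(z_1)\in\Omega$ tend to $q$. After passing to a subsequence we may assume that
\begin{equation}\label{half}
|\rho(y_{j+1})|\le\tfrac12|\rho(y_j)|\qquad\text{for all }j .
\end{equation}
Put $m_j=k_{j+1}-k_j$. Along some sequence of indices $j$, the mappings $H^{m_j}$ converge locally uniformly on $\Omega$ and on $B$ to a mapping $F$. From $H^{m_j}\circ H^{k_j}=H^{k_{j+1}}$ we obtain $F\circ G=G$ on $D$.

On $B$ we can write
\[
\rho\circ H^{m_j}=a_j\rho,\qquad\rho\circ F=a\rho,
\]
with smooth functions $a_j$ and $a$. The left sides converge in $C^1_{\rm loc}(B)$, so $a_j\to a$ locally uniformly along the chosen indices. For $z\in D$ near $z_1$, the point $G(z)\in\Omega\cap B$ is fixed by $F$, so $a(G(z))=1$. Letting $z\to z_1$ gives $a(q)=1$. On the other hand, $a_j(y_j)=\rho(y_{j+1})/\rho(y_j)\le1/2$ by \eqref{half}, so $a(q)\le1/2$. This is a contradiction.
\end{proof}

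\begin{proof}[Proof of Theorem \ref{main}]
Suppose that the iterates do not tend to the boundary uniformly on compact sets. By Montel's theorem, there is a subsequence $H^{k_j}\to G$ with $G(\Omega)\not\subset\partial\Omega$. Lemma \ref{dichotomy} gives $G(\Omega)\subset\Omega$. Theorem \ref{cartan} then shows that $\jac G\not\equiv0$, so $G(\Omega)$ has interior points.

We conclude with Cartan's classical argument. Put $m_j=k_{j+1}-k_j\ge1$, and let $F$ be the limit of a subsequence of $H^{m_j}$. Then $F\circ G=G$. So $F$ is the identity on an open set, and hence on $\Omega$. If $H(z)=H(w)$, then $H^{m_j}(z)=H^{m_j}(w)$ for all $j$, and therefore $z=w$. Thus $H$ is injective. Being proper, it is also surjective, and so it is an automorphism.
\end{proof}

\begin{proof}[Proof of Corollary \ref{attract}]
If $H$ had an attracting periodic point $z_1$ of period $m$, then $H^{mk}\to z_1$ near $z_1$. By Montel's theorem and the identity theorem, $H^{mk}\to z_1$ locally uniformly on all of $\Omega$. This contradicts Theorem \ref{cartan}.
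\end{proof}

\begin{proof}[Proof of Corollary \ref{topology}]
Suppose that $H$ is not an automorphism. By Theorem \ref{main}, a subsequence $H^{k_i}$ converges to a holomorphic mapping into $\partial\Omega$. Since $\partial\Omega$ contains no nonconstant disc, the limit is a constant $q$. Choose a ball $B$ about $q$ such that $\Omega\cap B$ is contractible, and a $j$-cycle $\gamma$ whose rational homology class is nonzero. For large $i$, the cycle $H^{k_i}_*\gamma$ lies in $\Omega\cap B$, so its class is zero.

On the other hand, a proper mapping of nonzero degree between oriented manifolds is surjective on rational homology. Since $H_j(\Omega;\mathbb Q)$ is finite dimensional, $H_*$ is also injective. This is a contradiction.
\end{proof}

\end{document}
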